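\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gr}{\mathfrak{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Bernstein problem for elliptic Weingarten surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
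\subjclass[2020]{53A10, 53C42, 35J60, 30C62}
\keywords{Weingarten surfaces, Bernstein problem, multigraphs, quasiconformal Gauss map, Harnack inequality}

\begin{document}

\begin{abstract}
We show that a complete elliptic Weingarten surface in $\R^3$ whose Gauss map takes values in a closed hemisphere is a plane or a cylinder. Neither uniform ellipticity nor a curvature bound is assumed. In particular, every entire elliptic Weingarten graph is a plane. This settles the Bernstein problem for these surfaces, both for graphs and for multigraphs. The same argument shows that a complete multigraph with quasiconformal Gauss map is a plane, which removes the bounded curvature hypothesis from a theorem of Fern\'andez, G\'alvez and Mira.
\end{abstract}

\maketitle

\section{Introduction}

An oriented surface $\Sigma$ immersed in $\R^3$ is an \emph{elliptic Weingarten surface} when its principal curvatures satisfy
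\begin{equation}\label{wein}
\kappa_2=f(\kappa_1),
\end{equation}
where $f$ is a decreasing, locally Lipschitz map of an unbounded open interval $I_f$ onto itself, with $f\circ f={\rm Id}$. All our surfaces are connected and of class $C^2$. In terms of the mean and Gauss curvatures, \eqref{wein} covers every equation $H=g(H^2-K)$ with $g\in C^1([0,\infty))$ and $4t\,g'(t)^2<1$. The equation is \emph{uniformly elliptic} if $f$ is globally Lipschitz, and \emph{of minimal type} if $f(0)=0$.

The model case is that of constant mean curvature. There, Bernstein's theorem classifies the entire graphs, and Hoffman, Osserman and Schoen \cite{HOS} classified the complete surfaces with Gauss image in a closed hemisphere. The corresponding questions for \eqref{wein} were raised by Rosenberg and Sa Earp \cite{RS} and by Sa Earp and Toubiana \cite[p.~699]{ST}.

\medskip
\noindent{\bf Bernstein problem:} \emph{Must an entire graph that satisfies \eqref{wein} be a plane?}

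\medskip
\noindent{\bf Bernstein problem for multigraphs:} \emph{Must a complete surface that satisfies \eqref{wein}, and has Gauss image in a closed hemisphere, be a plane or a cylinder?}
\medskip

For uniformly elliptic equations, the first problem is solved by Simon's theorem \cite{Si} on entire graphs with quasiconformal Gauss map. Fern\'andez, G\'alvez and Mira \cite{FGM} solved the second one in four situations: when the equation is uniformly elliptic, when $\Sigma$ has bounded second fundamental form, when $f(0)=0$ and $I_f\neq\R$, and when the equation is linear in $H$ and $K$. Barbieri, G\'alvez, Lian and Zhang \cite{BGLZ} recently extended results of the first two kinds to Lipschitz functions $f$. These works leave both problems open in general. For instance, they do not decide whether $\kappa_2=-\operatorname{arcsinh}\kappa_1$, $\kappa_1\geq0$, has a non-planar entire solution.

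We answer both questions for every $f$.

\medskip
\noindent{\bf Theorem A:} \emph{Let $\Sigma$ be a complete elliptic Weingarten surface whose Gauss image lies in a closed hemisphere. Then $\Sigma$ is a plane or a (possibly multiply covered) circular cylinder.}

\medskip
\noindent{\bf Corollary:} \emph{Every entire elliptic Weingarten graph is a plane.}
\medskip

No larger spherical cap can replace the hemisphere, as unduloids close to a cylinder show.

Our second result involves no equation. A surface with $K\leq 0$ has \emph{quasiconformal Gauss map} if
\begin{equation}\label{qc}
\kappa_1^2+\kappa_2^2\leq-\Lambda K
\end{equation}
for some constant $\Lambda>0$.

\medskip
\noindent{\bf Theorem B:} \emph{A complete surface that satisfies \eqref{qc} and whose Gauss image lies in a closed hemisphere is a plane.}
\medskip

This was known for entire graphs \cite{Si}, for Gauss maps of dilatation less than $3$ or under a growth condition on the total curvature (Hoy \cite{H1,H2}), and for surfaces with bounded second fundamental form \cite[Theorem A]{FGM}. For quasiconformal Gauss maps with $K\geq0$, the analogous statement is already in \cite[Section 2.2]{FGM}. We do not address Simon's question of whether it suffices in Theorem B that the Gauss map omit an open set.

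Both theorems come from a single statement. In Section \ref{sec:2} we define, for $k\geq0$ and $Q\geq1$, a class of surfaces $\cW(k,Q)$ by means of two curvature inequalities. For suitable $Q$, it contains the solutions of \eqref{wein} with $f(0)=k$ and, when $k=0$, those of \eqref{qc}.

\medskip
\noindent{\bf Theorem C:} \emph{Let $\Sigma\in\cW(k,Q)$ be complete, with Gauss image in a closed hemisphere. Then $\Sigma$ is a plane if $k=0$, and a cylinder of radius $1/k$ if $k>0$.}
\medskip

The approach of \cite{FGM} goes through a curvature estimate obtained by blow-up. Without uniform ellipticity, a blow-up limit need not have quasiconformal Gauss map. We avoid pointwise curvature bounds altogether, and prove instead a Harnack inequality for the angle function $\nu=\langle N,e_3\rangle$.

In Section \ref{sec:3} we obtain an interior area estimate for graphs. It is modelled on Simon's estimate for the quasiconformal case \cite{Si}, but it needs only the monotonicity of $f$. In Section \ref{sec:4} we use the classical length-area method to show that an area bound near an almost vertical point keeps the surface close to a vertical plane or cylinder.

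Section \ref{sec:5} concerns the largest horizontal disk over which $\Sigma$ is a graph around a given point. These disks were used in \cite{HRS,FGM}. We show that their radius is semiconcave, by an argument based on Ekeland's principle \cite{Ek}. The idea of excluding concave boundary points of an auxiliary incomplete metric goes back to Efimov \cite{Ef}. Semiconcavity gives the area bound that Section \ref{sec:4} requires, up to a logarithm, and this yields the Harnack inequality in Section \ref{sec:6}.

Theorems A, B and C are proved in Section \ref{sec:7}. For $k>0$, the final contradiction comes from the instability of the cylinder, as in \cite{ER,FGM}. We express it through a non-variational form of the logarithmic test function of \cite{FS}.

\section{Weingarten surfaces and curvature inequalities}\label{sec:2}

We denote the immersion by $X=(x,y,z)$, its Gauss map by $N=(N_1,N_2,\nu)$, and its shape operator by $S=-dN$. We write $\pi(x,y,z)=(x,y)$. Intrinsic open balls of $\Sigma$ are denoted by $\cB_r(p)$, and planar open disks by $D_r$.

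\subsection{The class $\cW(k,Q)$}
Fix $k\geq0$. For a unit tangent vector $\bt$, let
\[
B=S-k\,\bt\otimes\bt,\qquad J=-\det B .
\]
Thus $B$ compares $\Sigma$ with a tangent cylinder of curvature $k$. We let $|B|$ be its operator norm.

\begin{definition}
Let $Q\geq1$. We say that $\Sigma\in\cW(k,Q)$ if the following two conditions hold.
\begin{enumerate}
\item[(E1)] $\min\{|B|^2,|B|\}\leq QJ$ for every unit tangent vector $\bt$.
\item[(E2)] For each $M>0$, one of the two inequalities $\pm H\leq Q(M+|K|/M)$ holds on all of $\Sigma$. The sign may depend on $M$.
\end{enumerate}
\end{definition}

Condition (E1) implies
\begin{equation}\label{BJ}
J\geq0,\qquad |B|\leq Q(\sqrt J+J),\qquad K\leq k^2 .
\end{equation}
For the last inequality, take $\bt$ principal. This gives $(\kappa_1-k)\kappa_2\leq0$ and $(\kappa_2-k)\kappa_1\leq0$, so $K>0$ forces $\kappa_1,\kappa_2\in(0,k]$.

\begin{lemma}\label{class}
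If $\Sigma$ satisfies \eqref{wein} with $0\in I_f$ and $k=f(0)\geq0$, then $\Sigma\in\cW(k,Q)$ for some $Q$. If $\Sigma$ satisfies \eqref{qc}, then $\Sigma\in\cW(0,Q)$ for some $Q$.
\end{lemma}

\begin{proof}
The second claim is immediate, since $H^2\leq|S|^2\leq-\Lambda K$. For the first one, order the curvatures as $\kappa_1\geq\kappa_2$. As $f$ is a monotone, locally Lipschitz involution, there is $c\in(0,1/8]$ such that
\begin{equation}\label{bilip}
|f(x)-f(x_0)|\geq 8c\min\{|x-x_0|,1\}\qquad\text{for }x\in I_f,\ x_0\in\{0,k\}.
\end{equation}

Let $b_1\geq b_2$ be the eigenvalues of $B\neq0$, and let $t=\min\{|B|,1\}$. Suppose that $b_1=|B|$. We claim that $b_2\leq-ct$. Otherwise,
\[
S\geq k\,\bt\otimes\bt+tP-ct\,{\rm Id}
\]
for a rank one orthogonal projection $P$. The ordered eigenvalues of $k\,\bt\otimes\bt+tP$ are $k+t_1$ and $t_2$, with $t_i\geq0$ and $t_1+t_2=t$. So both $\kappa_1-k$ and $\kappa_2$ are at least $-ct$, and one of them is at least $t/4$. By \eqref{wein} and \eqref{bilip}, the other one is at most $-2ct$, a contradiction. If instead $-b_2=|B|$, the same argument with reversed inequalities gives $b_1\geq ct$. In both cases $J\geq ct|B|$, which is (E1).

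Now fix $M>0$. At least one of the implications
\[
\kappa_1\geq M\ \Rightarrow\ \kappa_2\leq-M,\qquad\qquad \kappa_2\leq-M\ \Rightarrow\ \kappa_1\geq M
\]
holds on all of $\Sigma$. Indeed, a point violating the first one would have both curvatures strictly larger than a point violating the second one, whereas $f$ is decreasing. Assume the first implication. Then $H\leq M$ where $\kappa_1<M$, and $H\leq\kappa_1\leq|K|/M$ elsewhere. The second implication bounds $-H$ in the same way. This proves (E2).
\end{proof}

From now on, $\Sigma\in\cW(k,Q)$, and $C$ denotes positive constants that depend only on $Q$.

\subsection{A modified Gauss map}
Where $N_1^2<1$, write
\[
N=(N_1,\sigma\cos\theta,\sigma\sin\theta),\qquad\sigma=\sqrt{1-N_1^2},
\]
and define the $C^1$ map
\[
w=(\xi,\theta),\qquad \xi=N_1+kx .
\]
The vectors $\bt=(\sigma,-N_1\cos\theta,-N_1\sin\theta)$ and $\be=(0,-\sin\theta,\cos\theta)$ form an orthonormal tangent frame. \emph{In what follows, $B$ and $J$ refer to this $\bt$.} We write $B_0$ and $J_0$ for the same quantities when $\bt$ is taken horizontal.

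Since $dN=\sigma^{-1}dN_1\,\bt+\sigma\,d\theta\,\be$ and $dx=\sigma\langle\cdot,\bt\rangle$, we have
\begin{equation}\label{dw}
d\xi=-\sigma\langle B\,\cdot,\bt\rangle,\qquad d\theta=-\sigma^{-1}\langle B\,\cdot,\be\rangle,\qquad d\theta\wedge d\xi=J\,dA,
\end{equation}
where $dA$ is the area form of the frame $(\bt,\be)$. By (E1), $|dw|^2$ is locally bounded by a multiple of $J$. So, up to orientation, $w$ is locally quasiregular. By Stoilow's theorem \cite[Section 5.5]{AIM}, \emph{$w$ is either open or constant} on any connected open set where it is defined.

This gives a short proof of the next lemma, which is Lemma A of \cite{FGM} in the Weingarten case.

\begin{lemma}\label{closed}
If $\nu\geq0$, then either $\nu>0$, or $\Sigma$ lies in a vertical plane ($k=0$) or in a vertical cylinder of radius $1/k$ ($k>0$).
\end{lemma}

\begin{proof}
Suppose that $\nu(p)=0$, and rotate about the vertical axis so that $N(p)=e_2$. Then $\theta$ has a local minimum at $p$, so $w$ is constant near $p$. Hence $\nu=0$ and $B_0=B=0$ near $p$. By connectedness, $\nu$ and $B_0$ vanish on $\Sigma$. So $\pi(N+kX)$ is constant, and the lemma follows.
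\end{proof}

\subsection{Multigraphs}
We call $\Sigma$ a \emph{multigraph} if $\nu>0$. In that case $w:\Sigma\to\R\times(0,\pi)$ is globally defined, and $\pi:\Sigma\to\R^2$ is a local diffeomorphism. We refer to $dx^2+dy^2$ as the \emph{flat metric} of $\Sigma$. A \emph{lift} of a planar set is a continuous section of $\pi$ over it, or the image of such a section. Two lifts of a connected set coincide if they share a point.

The \emph{graph radius} $\gr(q)\in(0,\infty]$ is the radius of the largest disk centered at $\pi(q)$ that has a lift through $q$. Assume that $\Sigma$ is complete. By lifting radial segments, we see that
\begin{equation}\label{nur}
\nu\geq\mu\ \text{ on }\cB_R(q)\quad\Longrightarrow\quad\gr(q)\geq\mu R .
\end{equation}

If $\gr$ is infinite at one point, $\Sigma$ is an entire graph. Otherwise, $\gr$ is $1$-Lipschitz for the flat metric, and the maximal disk at $q$ has a boundary point $x_0$ such that the lift of the radius ending at $x_0$ diverges in $\Sigma$. (If there were no such point, the lift would extend across the whole boundary circle.) We call $x_0$ a \emph{singular point} for $q$. Then
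\begin{equation}\label{sing}
\gr(q')\leq|\pi(q')-x_0|\quad\text{for $q'$ near $q$, with equality at $q$}.
\end{equation}
In particular, the flat gradient of $\gr$ has norm $1$ almost everywhere.

\section{An area estimate for graphs}\label{sec:3}

In this section we prove the following estimate. It is the only place where (E2) is used.

\begin{lemma}\label{area}
Let $z=u(x,y)$ be an upwards oriented graph in $\cW(k,Q)$, defined on a neighborhood of $\overline{D}_{32\rho}$, where $k\rho\leq1$. Then $\int_{D_\rho}|K|\,dx\,dy\leq C$. Moreover, for $s\geq\rho$ and $z_0\in\R$, the part of the graph over $D_\rho$ with $|z-z_0|<s$ has area at most $C\rho s$.
\end{lemma}

\begin{proof}
All integrals in this proof are taken with respect to $dx\,dy$. The field $T=Du/\sqrt{1+|Du|^2}$ satisfies $|T|<1$, $\dv T=2H$ and $\det DT=K$. Any planar $C^1$ field satisfies, as distributions,
\[
2\det DT=2\dv(T\dv T)-\sum_{i,j}\partial_i\partial_j(T_iT_j).
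\]
So, for every test function $\zeta$,
\begin{equation}\label{ids}
2\int\zeta H=-\int\langle T,D\zeta\rangle,\qquad
\int\zeta K=-2\int H\langle T,D\zeta\rangle-\frac12\int D^2\zeta(T,T).
\end{equation}

Write $E(D)=\int_D|K|$, and consider concentric disks $D_t\subset D_{2t}\subset D_{4t}$ contained in $D_{32\rho}$. By (E2), either the positive or the negative part of $H$ is at most $Q(M+|K|/M)$. The first identity in \eqref{ids} then controls the other part, and
\begin{equation}\label{H1}
\int_{D_{2t}}|H|\leq C\Big(t+Mt^2+\frac1M E(D_{4t})\Big)\qquad\text{for every }M>0 .
\end{equation}
Since $|K|\leq2k^2-K$, the second identity gives $E(D_t)\leq C+Ct^{-1}\int_{D_{2t}}|H|$. Taking $M=L/t$ with $L\geq1$, we obtain
\begin{equation}\label{absorb}
E(D_t)\leq CL+\frac CL\,E(D_{4t}).
\end{equation}

Let $E^*<\infty$ be the supremum of $E(D_t)$ over all disks with $D_{8t}\subset D_{32\rho}$. Any such disk is covered by a universal number of disks of radius $t/8$ centered in it. The concentric disks of radius $t/2$ again compete for $E^*$. Thus \eqref{absorb} gives $E^*\leq CL+CE^*/L$, and choosing $L$ large we get $E^*\leq C$. In particular, $E(D_{4\rho})\leq C$, and $\int_{D_{2\rho}}|H|\leq C\rho$ by \eqref{H1}.

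Finally, let $\zeta$ be a cutoff for $D_\rho$ in $D_{2\rho}$, and let $v$ be the truncation of $u-z_0$ at the levels $\pm s$. Testing $\dv T=2H$ with $\zeta v$ gives
\[
\int_{\{|u-z_0|<s\}}\zeta\,\langle T,Du\rangle\leq s\int\big(|D\zeta|+2\zeta|H|\big)\leq C\rho s .
\]
The area bound follows, since $\sqrt{1+|Du|^2}\leq1+\langle T,Du\rangle$.
\end{proof}

\section{Multigraphs near an almost vertical point}\label{sec:4}

Throughout Sections \ref{sec:4}--\ref{sec:6}, $\Sigma\in\cW(k,Q)$ is a complete multigraph. Integrals on $\Sigma$ are taken with respect to $dA$, unless stated otherwise. We put
\[
\bc=\pi(N+kX):\Sigma\to\R^2 .
\]
This map is constant on a vertical cylinder of curvature $k$.

Given $p\in\Sigma$, we use \emph{adapted coordinates}. These are obtained by a translation and a rotation about the vertical axis, so that $X(p)=0$, $N_1(p)=0$ and $N_2(p)\geq0$. Then $\xi(p)=0$ and $\theta(p)\leq2\nu(p)$. Consider numbers $s,\tau$ with
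\begin{equation}\label{adm}
ks\leq\tfrac18,\qquad \nu(p)\leq\tau\leq\min\{s,\tfrac18\},
\end{equation}
and define
\[
\psi(q)=\inf_\gamma\Big\{\frac{{\rm length}(\gamma)}{s}+\frac1\tau\max_\gamma|w-w(p)|\Big\},\qquad U_t=\{\psi<t\},
\]
where $\gamma$ runs over the paths in $\Sigma$ from $p$ to $q$. The function $\psi$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{dpsi}
|d\psi(V)|\leq|V|/s+|dw(V)|/\tau .
\end{equation}
Each point of $U_t$ is joined to $p$ inside $U_t$ by a path of length less than $ts$. So $U_t$ is open, connected and relatively compact. Note that $U_t$ is the set $U_1$ associated to the pair $(ts,t\tau)$.

Let $y=y_0(x)$ be the arc of curvature $k$ given by $y_0(0)=0$ and $y_0'=kx/\sqrt{1-k^2x^2}$.

\begin{lemma}\label{strip}
On $U_1$ we have $|x|,|z|<s$, $|N_1|\leq1/4$, $N_2\geq1/2$ and $\theta/2\leq\nu\leq\theta\leq3\tau$. Moreover,
\[
|y-y_0(x)|\leq C\tau s,\qquad|\bc-\bc(p)|\leq C\tau,\qquad J_0\leq C(J+k^2\nu^2).
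\]
\end{lemma}

\begin{proof}
The first claims follow from $|w-w(p)|<\tau$ and \eqref{adm}. We also get
\[
N=\big(-kx,\sqrt{1-k^2x^2},0\big)+O(\tau).
\]
Since $\langle N,dX\rangle=0$, this implies $|\nabla(y-y_0(x))|\leq C\tau$. Integrating along a path in $U_1$ of length less than $s$ bounds $y-y_0(x)$. The bound for $\bc$ follows, as $ky_0=1-\sqrt{1-k^2x^2}$.

Finally, $\bt$ makes an angle $O(\nu)$ with the horizontal tangent line. So $|B_0-B|\leq Ck\nu$, and $J_0\leq J+Ck\nu|B|+Ck^2\nu^2$. We conclude by \eqref{BJ}, since $k\nu\leq3ks\leq1$.
\end{proof}

A priori, $U_1$ could be very small. We prove next that an area bound forces it to contain a ball of radius comparable to $s$. The integer $n$ in the statement will be used to absorb a logarithmic loss in Section \ref{sec:6}.

\begin{proposition}\label{core}
There is $C_1=C_1(Q)\geq1$ with the following property. Assume \eqref{adm}. Suppose that, for some $\cA\geq1$ and some integer $n\geq1$,
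\[
\Area(U_t)\leq\cA t^2s^2\qquad\text{for }t=1,\tfrac12,\dots,2^{1-n},
\]
and that
\begin{equation}\label{taubig}
\tau\geq2^nC_1\cA\exp\big(C_1\cA/\sqrt n\big)\,\nu(p).
\end{equation}
Then, for $r=2^{-n}s/C_1$, we have $\cB_r(p)\subset U_1$ and $\int_{\cB_r(p)}J_0/\nu^2\leq C_1\cA$.
\end{proposition}

\begin{proof}
The constants $C,\eta,a$ below do not depend on $C_1$, which is chosen large at the end. Put $G=1/s+\sqrt J/\tau$. Evaluating on an orthonormal eigenbasis of $B$, we get from \eqref{dw} and \eqref{dpsi} that, on $U_1$,
\begin{equation}\label{wedge}
|d\psi\wedge d\xi|+|d\psi\wedge d\theta|\leq C\Big(\frac{|B|}s+\frac J\tau\Big)\leq CG\sqrt J .
\end{equation}
The last inequality uses \eqref{BJ} and $\tau\leq s$.

\medskip
\noindent{\bf Step 1:} \emph{There is $a=a(Q)\in(0,1/16]$ such that}
\begin{equation}\label{step1}
\int_{U_{4at}}G^2\leq C\cA t^2\qquad\text{for }t=1,\tfrac12,\dots,2^{1-n}.
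\end{equation}

For $\eta\in(0,1]$, let $F=\max\{\eta\tau(1-\psi)-\theta,0\}$ and $\Omega=\{F>0\}$. Since $\theta>0$ on $\Sigma$, we have $\Omega\subset U_1$. So $F$ is Lipschitz with compact support, and $\int dF\wedge d\xi=0$. By \eqref{dw} and \eqref{wedge},
\[
\int_\Omega J\leq\eta\tau\int_\Omega|d\psi\wedge d\xi|\leq C\eta\int_\Omega\Big(\frac{\tau^2}{s^2}+J\Big).
\]
Fix $\eta$ with $C\eta\leq1/2$. Then $\int_\Omega J\leq\cA\tau^2$.

Put $a=\eta/16$. By \eqref{taubig}, $\theta(p)\leq2^{-n}\eta\tau$, and this implies $U_{4a}\subset\Omega$. So \eqref{step1} holds for $t=1$. The other cases follow from the same argument applied to $(ts,t\tau)$.

\medskip
\noindent{\bf Step 2:} \emph{A logarithmic energy bound.}

Let $\chi=\min\{1,\max\{4-\psi/a,0\}\}$. From $\int d(\chi^2/\theta)\wedge d\xi=0$ and \eqref{wedge},
\[
\int\frac{\chi^2J}{\theta^2}\leq C\int_{U_{4a}}\frac{\chi\sqrt J}{\theta}\,G .
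\]
By the Cauchy--Schwarz inequality and \eqref{step1},
\begin{equation}\label{step2}
\int_{U_{3a}}J/\theta^2\leq C\cA .
\end{equation}
The $n$ sets $U_{3at}\setminus U_{2at}$, for $t=1,\dots,2^{1-n}$, are disjoint. We fix one value of $t$ for which the integral of $J/\theta^2$ over this set is at most $C\cA/n$.

\medskip
\noindent{\bf Step 3:} \emph{The oscillation of $w$.}

Let $\phi$ be either $\xi$ or $\log\theta$. We claim that, for $0<t_1<t_2$,
\begin{equation}\label{la}
(t_2-t_1)\osc_{U_{t_1}}\phi\leq\int_{U_{t_2}\setminus U_{t_1}}|d\psi\wedge d\phi| .
\end{equation}
This is trivial if $w$ is constant, so assume that $w$ is open. For $t'\in(t_1,t_2)$, the set $w(U_{t'})$ is open and bounded, and its boundary lies in $w(\{\psi=t'\})$. Every straight line that meets $w(U_{t_1})$ meets this boundary. Hence $(\psi,\phi)$ maps $U_{t_2}\setminus U_{t_1}$ onto a set that contains the rectangle $(t_1,t_2)\times\phi(U_{t_1})$. The area formula gives \eqref{la}.

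We now combine \eqref{la} with \eqref{wedge}, \eqref{step1}, \eqref{step2} and the choice of $t$. This yields
\[
\osc_{U_{2at}}\log\theta\leq\frac{C\cA}{\sqrt n},\qquad\osc_{U_{at}}\xi\leq C\cA\sup_{U_{2at}}\theta .
\]
Therefore, by \eqref{taubig},
\[
|w-w(p)|\leq C\cA\exp(C\cA/\sqrt n)\,\nu(p)\leq at\tau/4\qquad\text{on }U_{at}.
\]

A path from $p$ of length at most $ats/2$ cannot leave $U_{at}$, since at its first exit point we would have $at=\psi\leq at/2+at/4$. Thus $\cB_{ats/2}(p)\subset U_{at}$. The bound for $J_0/\nu^2$ follows from \eqref{step2} and Lemma \ref{strip}, because $k^2\Area(U_1)\leq\cA$.
\end{proof}

\section{The graph radius of a complete multigraph}\label{sec:5}

In this section we prove the following property, and deduce from it an area bound for $U_1$.

\begin{theorem}\label{concave}
Suppose that $\gr$ is finite, and let $\gamma(t)$ be a lift of a straight segment of $\R^2$ parametrized with unit speed. Then $\gr(\gamma(t))-kt^2/2$ is concave.
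\end{theorem}

\begin{proof}
Assume the contrary. After a shift of the parameter, there are $\mu>k$ and $m\in\R$ such that
\begin{equation}\label{touch}
\gr(\gamma(t))\geq r_0+mt+\mu t^2/2\quad\text{for all small }|t|,\qquad r_0=\gr(\gamma(0)).
\end{equation}

\noindent{\bf Step 1:} \emph{A singular point on a concave boundary.}

Choose Euclidean coordinates $Y=(Y_1,Y_2)$ in $\R^2$, centered at a singular point for $\gamma(0)$, such that $\pi(\gamma(t))=(m_1t,\,r_0+m_2t)$. Here $m_1^2+m_2^2=1$. Comparing \eqref{touch} with \eqref{sing} to second order, we find that $m=m_2$ and $m_1\neq0$.

For small $|t|$, the lifted maximal disks at the points $\gamma(t)$ all contain $\gamma(0)$. So they agree on their overlaps. Take a small $Y$ with $Y_2>-\mu Y_1^2/2$, and put $t=Y_1/m_1$. Then
\[
|\pi(\gamma(t))-Y|=r_0+mt-Y_2<\gr(\gamma(t)).
\]
Hence, for some $\rho>0$, there is a lift $\Phi$ of the domain
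\[
\Omega=\{|Y|<2\rho,\ Y_2>-\mu Y_1^2/2\}
\]
for which the points $q_j=\Phi(0,1/j)$ diverge in $\Sigma$.

\medskip
\noindent{\bf Step 2:} \emph{Choice of an almost vertical point.}

Fix $\kappa\in(k,\mu)$, and let
\[
h=Y_2+\kappa Y_1^2/2,\qquad E=\Phi(\{|Y|\leq\rho,\ h>0\}).
\]
Let $\ep>0$ be small, depending only on $Q$ and $\kappa-k$. By completeness, $\sqrt h-\ep\dist(\cdot,q_j)$ attains its maximum over $\overline E$ at a point $p_j$. This maximum is positive. So $p_j\in E$ and $\dist(p_j,q_j)$ is bounded, and thus $p_j$ diverges. The origin is the only point of $\{|Y|\leq\rho,\ h\geq0\}$ outside $\Omega$. Therefore $\pi(p_j)\to0$.

Write $p=p_j$ and $s=\sqrt{h(p)}$, with $j$ large. By maximality,
\begin{equation}\label{ekeland}
\sqrt h\leq s+\ep\dist(\cdot,p)\qquad\text{on }E .
\end{equation}
In particular, $|\nabla h|\leq2\ep s$ at $p$. In coordinates adapted to $p$, this gives $|h_x|\leq2\ep s$ and $|h_y|\,\nu\leq2\ep s$ at $p$. As $j\to\infty$, we have $s\to0$, and so $|h_y(p)|\to1$ and $h_{xx}\to\kappa$. Thus, for large $j$, we have $\nu(p)\leq3\ep s$, and Taylor's formula gives
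\begin{equation}\label{taylor}
h\geq s^2+\tfrac12(\kappa-k)x^2-|y-y_0(x)|-5\ep s^2
\end{equation}
on the strip $\cS=\{|x|<2s,\ |y-y_0(x)|<s^2/2\}$. In particular, $\cS\subset\pi(E)$.

\medskip
\noindent{\bf Step 3:} \emph{The contradiction.}

Take $\tau=\sqrt\ep\,s$, so that \eqref{adm} holds. By Lemma \ref{strip}, $|y-y_0(x)|\leq C\sqrt\ep\,s^2$ on $U_1$. As $U_1$ is connected, it lies in the graph $\Phi(\cS)\subset E$. Its projection is covered by at most $C/s$ disks of radius $s^2/200$ centered on the arc $y=y_0(x)$, $|x|\leq s$. Lemma \ref{area} applies to each of these disks, and so $\Area(U_1)\leq Cs^2$.

Since $\tau/\nu(p)\geq1/(3\sqrt\ep)$, Proposition \ref{core} applies with $n=1$ if $\ep$ is small. It gives $\cB_r(p)\subset U_1$ for $r=s/(2C_1)$. On this ball $|\nabla x|=\sigma\geq1/2$, so the ball contains a point with $x\geq r/4$. At that point, \eqref{ekeland} and \eqref{taylor} yield
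\[
(1+\ep)^2\geq1+\frac{\kappa-k}{128\,C_1^2}-C\sqrt\ep .
\]
This is false for small $\ep$.
\end{proof}

\begin{lemma}\label{logarea}
There is $c_0=c_0(Q)>0$ with the following property. Assume \eqref{adm}, and put $b=\tau s$. If $\gr\geq\delta$ on $U_1$, where $0<\delta\leq b$ and $kb^2\leq c_0\delta$, then
\[
\Area(U_1)\leq Cs^2\log(2b/\delta).
\]
\end{lemma}

\begin{proof}
Let $\hat\gr=\min\{\gr,b\}$. By Theorem \ref{concave}, $\hat\gr-kt^2/2$ is concave along lifted segments. (This is trivial if $\gr\equiv\infty$.) Let $V$ be the union of the lifted disks with center $q\in U_1$ and radius $\hat\gr(q)/100$. Then $V$ is open and connected, $\hat\gr\geq\delta/2$ on $V$, and
\[
\pi(V)\subset\{|x|<2s,\ |y-y_0(x)|\leq Cb\}.
\]
Fix one of the directions $e_\pm=(1,\pm1)/\sqrt2$. Every line with this direction meets $\pi(V)$ in a set of diameter at most $Cb$.

\emph{We claim that all the points of $V$ over one such line lie on a single lifted segment.} For $q,q'\in V$, write $q\sim q'$ if they are joined in $\Sigma$ by a lifted segment, possibly trivial, with the chosen direction. This is an equivalence relation. Its quotient map is open, since a lifted segment can be displaced slightly.

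On such a segment, concavity gives $\hat\gr\geq\delta/2-Ckb^2\geq\delta/4$, if $c_0$ is small. So the lift extends to the $\delta/4$-neighborhood of the segment. It follows that the relation is closed, and hence that $V/\!\sim$ is Hausdorff. A non-zero linear function that is constant on our lines induces a local homeomorphism from $V/\!\sim$ to $\R$. Thus $V/\!\sim$ is a connected Hausdorff $1$-manifold. A local homeomorphism from such a manifold to $\R$ is injective, and this proves the claim.

Consider one of these segments, with endpoints in $V$, parametrized by $0\leq t\leq Cb$. The concave function $\hat\gr-kt^2/2$ takes values in $[\delta/8,b]$, and has at most two intervals of monotonicity. Hence the total variation of $\log\hat\gr$ on the segment is at most
\[
2\log(8b/\delta)+Ckb^2/\delta\leq C\log(2b/\delta).
\]
Since the flat gradient of $\hat\gr$ has norm $1$ almost everywhere on $\{\gr<b\}$,
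\[
1/\hat\gr\leq1/b+|\partial_{e_+}\log\hat\gr|+|\partial_{e_-}\log\hat\gr|\qquad\text{a.e.}
\]
By the claim and Fubini's theorem,
\begin{equation}\label{whitney}
\int_V\frac{dx\,dy}{\hat\gr}\leq Cs\log(2b/\delta).
\end{equation}

Finally, apply Vitali's covering lemma in the flat metric. We obtain points $q_i\in U_1$ such that the lifted disks centered at them with radii $\hat\gr(q_i)/500$ are disjoint, while those with radii $\hat\gr(q_i)/100$ cover $U_1$. By Lemma \ref{area}, $\Area(U_1)\leq Cs\sum_i\hat\gr(q_i)$. By disjointness, $\sum_i\hat\gr(q_i)$ is at most a constant times the integral in \eqref{whitney}.
\end{proof}

\section{A Harnack inequality for the angle function}\label{sec:6}

We now prove the main estimate of the paper.

\begin{theorem}\label{harnack}
There are $\ep_*,t_*,C_*>0$, depending only on $Q$, with the following property. If $kR\leq1/8$ and $\nu(q)\leq\ep_*\min\{R,1\}$, then the ball $\cB=\cB_{t_*R}(q)$ satisfies
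\begin{equation}\label{har}
\sup_\cB\nu+\osc_\cB\bc\leq C_*\,\nu(q),\qquad\int_\cB\frac{J_0}{\nu^2}\leq C_* .
\end{equation}
\end{theorem}

We first prove it under a lower bound for $\nu$. It is essential that $t_0$ and $C_*$ below do not depend on this bound.

\begin{assertion}\label{cond}
There are $t_0\in(0,1)$ and $C_*$, depending only on $Q$, and for each $\Lambda\geq1$ there is $\ep=\ep(Q,\Lambda)>0$, with the following property. If
\[
kR\leq1/8,\qquad\nu(p)\leq\ep\min\{R,1\},\qquad\nu\geq\nu(p)/\Lambda\ \text{ on }\cB_R(p),
\]
then \eqref{har} holds for $q=p$ and $\cB=\cB_{t_0R}(p)$.
\end{assertion}

\begin{proof}
Put $s=R/2$ and $\tau=L\nu(p)$. We will choose $n=n(Q)$, then $L\geq\max\{\Lambda,2^n\}$, and finally $\ep$. We take $\ep$ so small that \eqref{adm} holds and $\tau\leq c_0/L^2$.

By \eqref{nur}, $\gr\geq s\nu(p)/\Lambda\geq\tau s/L^2$ on $\cB_s(p)$. For $2^{-n}\leq t\leq1$, we can thus apply Lemma \ref{logarea} to the pair $(ts,t\tau)$, with $\delta=t^2\tau s/L^2$. We obtain
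\[
\Area(U_t)\leq\cA t^2s^2,\qquad\cA=C_2\log L,
\]
where $C_2=C_2(Q)\geq2$. Choose $n$ so that $C_1C_2/\sqrt n\leq1/2$. Then \eqref{taubig} holds as soon as
\[
L\geq2^nC_1C_2\sqrt L\log L,
\]
which is true for large $L$. By Proposition \ref{core}, $\cB_r(p)\subset U_1$ for $r=2^{-n}s/C_1$. Note that $r/R$ depends only on $Q$.

On $\cB_r(p)$ we have $N_2\geq1/2$. By lifting radial segments of the $(x,z)$-plane, we see that $\cB_r(p)$ contains a graph over the disk of radius $r/2$ in that plane, and that this graph contains $\cB_{r/2}(p)$. So $\Area(\cB_{r/2}(p))\leq2\pi(r/2)^2$.

We now apply Proposition \ref{core} a second time, with $n=1$ and $\cA=2\pi$, to the pair $(r/2,L'\nu(p))$. Here $L'=L'(Q)$ is chosen so that \eqref{taubig} holds, and \eqref{adm} is satisfied after decreasing $\ep$. Together with Lemma \ref{strip}, this gives \eqref{har} on the ball of radius $r/(4C_1)$, with constants depending only on $Q$.
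\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
Fix an integer $m\geq1$ with $(1+t_0/4)^m>C_*$, and let $\ep_*=\ep(Q,2^m)/2$. Put $\varrho=R-\dist(q,\cdot)$. Let $p$ maximize $\varrho^m/\nu$ on the closure of $\cB_R(q)$, and let $\varrho_0=\varrho(p)>0$. Then
\[
\nu(p)\leq(\varrho_0/R)^m\nu(q)\leq\ep_*\min\{\varrho_0,1\},\qquad\nu\geq2^{-m}\nu(p)\ \text{ on }\cB_{\varrho_0/2}(p).
\]
By Assertion \ref{cond}, the estimates \eqref{har} hold on $\cB_{t_0\varrho_0/2}(p)$, with $\nu(p)$ in place of $\nu(q)$.

Suppose that $\dist(p,q)\geq t_0\varrho_0/4$. Consider the point at distance $t_0\varrho_0/4$ from $p$ on a shortest path to $q$. By maximality, it satisfies
\[
\nu\geq(1+t_0/4)^m\nu(p)>C_*\nu(p),
\]
which is impossible. So $\dist(p,q)<t_0\varrho_0/4$. Hence $\varrho_0>R/2$ and $\cB_{t_0R/8}(q)\subset\cB_{t_0\varrho_0/2}(p)$. Since $\nu(p)\leq\nu(q)$, the theorem holds with $t_*=t_0/8$.
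\end{proof}

\section{Bernstein-type theorems}\label{sec:7}

By Lemma \ref{closed}, Theorem C reduces to the following statement.

\begin{theorem}\label{main}
If $\Sigma\in\cW(k,Q)$ is a complete multigraph, then $k=0$ and $\Sigma$ is a plane.
\end{theorem}

\begin{proof}
We first show that $\inf\nu>0$. Suppose, to the contrary, that $\nu(q_j)\to0$.

\medskip
\noindent{\bf Step 1:} \emph{This is impossible if $k=0$.}

In this case we may let $R\to\infty$ in Theorem \ref{harnack}. We get $\sup_\Sigma\nu\leq C_*\nu(q_j)$ for all large $j$, which contradicts $\nu>0$.

\medskip
\noindent{\bf Step 2:} \emph{This is impossible if $k>0$.}

Fix $R_0>0$. Apply Theorem \ref{harnack}, with $R=1/(8k)$, a bounded number of times along shortest paths from $q_j$. We find that $\sup\nu$ and $\osc\bc$ over $\cB_{2R_0}(q_j)$ tend to zero.

Hence the radial projection of this ball onto the vertical cylinder of radius $1/k$ with axis through $\bc(q_j)/k$ is a local diffeomorphism, and it distorts lengths by a factor $1+o(1)$. Lifting the exponential map of the cylinder, we obtain local diffeomorphisms $D_{R_0}\to\cB_{2R_0}(q_j)$ with the same property. We pull all quantities back to $D_{R_0}$. By covering $D_{R_0}$ with a fixed number of small disks, we see from \eqref{har} that $\int J_0/\nu^2$ stays bounded. Therefore, using \eqref{BJ},
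\begin{equation}\label{small}
\int_{D_{R_0}}\Big(\frac{J_0}\nu+|B_0|\Big)\longrightarrow0 .
\end{equation}

Write $N=\cos\beta\,\bn+\sin\beta\,e_3$, with $\bn=(\cos\phi,\sin\phi,0)$ and $\nu=\sin\beta$. Let $\omega_1,\omega_2$ be the coframe dual to the tangent frame
\[
(-\sin\phi,\cos\phi,0),\qquad-\sin\beta\,\bn+\cos\beta\,e_3 .
\]
Put $dA=\omega_1\wedge\omega_2$, and let $b_{il}$ be the entries of $B_0$ in this frame. From $dN=-S$,
\[
\alpha:=\cos\beta\,d\phi+k\omega_1=-(b_{11}\omega_1+b_{12}\omega_2),\qquad d\beta=-(b_{12}\omega_1+b_{22}\omega_2).
\]
Also, $d\omega_1=\sin\beta\,d\phi\wedge\omega_2$ and $K=kb_{22}-J_0$. It follows that
\[
d\beta\wedge\alpha=J_0\,dA,\qquad d\alpha=-\tan\beta\,\big(k^2+J_0+k(b_{11}-b_{22})\big)\,dA .
\]
Here exterior derivatives are taken in the weak sense. This is legitimate, because $\omega_1$ and $\alpha$ are sums of terms $g_1\,dg_2$ with $g_1,g_2\in C^1$.

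For $\chi\in C^1_c(D_{R_0})$, the identity $\int d(\chi^2\cot\beta\,\alpha)=0$ now reads
\[
\int\chi^2\Big(\frac{J_0}{\nu^2}+k^2+J_0+k(b_{11}-b_{22})\Big)=2\int\chi\cot\beta\,d\chi\wedge\alpha .
\]
By \eqref{BJ} and \eqref{small},
\[
\int\chi^2\Big(\frac{J_0}{\nu^2}+k^2\Big)\leq2Q\int|\chi|\,|\nabla\chi|\frac{\sqrt{J_0}}\nu+o(1)\leq\int\chi^2\frac{J_0}{\nu^2}+Q^2\int|\nabla\chi|^2+o(1).
\]
Letting $j\to\infty$, we get $k^2\int\chi^2\leq Q^2\int|D\chi|^2$ in the Euclidean metric. Since $R_0$ is arbitrary, this holds for all $\chi\in C_c^1(\R^2)$. Dilating $\chi$ gives a contradiction.

\medskip
\noindent{\bf Step 3:} \emph{Entire graphs with bounded gradient.}

We now know that $\inf\nu>0$. By \eqref{nur}, $\Sigma$ is an entire graph $z=u(x,y)$, and $Du$ is bounded.

For $\ep>0$, the function $u-\ep(x^2+y^2)$ attains a maximum. At that point $S\leq2\ep\,{\rm Id}$. So $|B|\geq k-2\ep$ and $J\leq2\ep|B|$ there. If $k>0$, this contradicts (E1) for small $\ep$. Hence $k=0$, $B=S$ and $J=-K$.

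By Lemma \ref{area}, $\int_{\R^2}|K|\,dx\,dy<\infty$. Let $\chi$ be a cutoff for $D_R$ in $D_{2R}$. We have $\det D^2u\leq K\leq0$, and
\[
\int\chi\det D^2u\,dx\,dy=-\int u_x\,d\chi\wedge du_y .
\]
By \eqref{BJ}, there is a constant $C'$, independent of $R$, such that
\[
\int_{D_R}|K|\,dx\,dy\leq\frac{C'}R\int_{D_{2R}\setminus D_R}\big(\sqrt{|K|}+|K|\big)\,dx\,dy .
\]
The right-hand side tends to zero as $R\to\infty$, by the Cauchy--Schwarz inequality. So $K\equiv0$, and (E1) gives $S\equiv0$.
\end{proof}

Theorem B follows from Theorem C and Lemma \ref{class}. For Theorem A, we must also treat the equations that admit neither planes nor cylinders.

\begin{proof}[Proof of Theorem A]
Let $\alpha_0$ be the fixed point of $f$. Reversing the orientation if necessary, we may assume that $\alpha_0\geq0$. If $0\in I_f$, then $f(0)\geq0$, and Lemma \ref{class} and Theorem C give the result.

Suppose that $0\notin I_f$. We will reach a contradiction. In this case $I_f=(a,\infty)$ with $a\geq0$, so both principal curvatures are positive. A complete surface with $K>0$ bounds a convex body $\mathcal K$ (see \cite{vH}). In particular, $N$ is the inner normal of $\mathcal K$, and $\int_\Sigma K\leq4\pi$. Since $N$ is not surjective, $\mathcal K$ is unbounded, and so it contains a solid half-cylinder.

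Fix a small $\rho>0$ with $1/\rho\in I_f$. Let $\mathcal K_\rho$ be the set of centers of the balls of radius $\rho$ contained in $\mathcal K$. It is an unbounded convex body, so $\partial\mathcal K_\rho$ has infinite area. Each point of $\partial\mathcal K_\rho$ is the center of a ball that touches $\Sigma$ from inside. Thus $\partial\mathcal K_\rho$ lies in the image of the set
\[
Z=\{\kappa_1,\kappa_2\leq1/\rho\}\subset\Sigma
\]
under the map $X+\rho N$. On $Z$, the Jacobian $(1-\rho\kappa_1)(1-\rho\kappa_2)$ of this map lies in $[0,1]$. Hence $Z$ has infinite area. But \eqref{wein} gives $\kappa_1,\kappa_2\geq f(1/\rho)>0$ on $Z$. This contradicts $\int_\Sigma K\leq4\pi$.
\end{proof}

An entire graph is complete, has Gauss image in a hemisphere, and is not a cylinder. So the Corollary follows from Theorem A.

\end{document}
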